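\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,hyperref}
\usepackage[T1]{fontenc}
\usepackage[a4paper,vmargin={2cm,3cm},includehead]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\lE}{\mathbb E^{\log}}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\CP}{\mathcal P}
\newcommand{\CL}{\mathcal L}
\newcommand{\bd}{\mathbf d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Multiplicative functions with bounded partial sums]{Sparse and complex valued multiplicative functions with bounded partial sums}
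\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all complex valued multiplicative functions that have bounded partial sums and satisfy $|f(p)|\geq 1$ on a set of primes of positive upper density. Up to a factor $n^{it}$, they are convolutions of Dirichlet characters with absolutely summable functions. Within this class, this solves a problem of Ruzsa. It also shows that Chudakov's conjecture remains true for functions that vanish on all but a small positive proportion of the primes, whereas earlier work needed the support to have positive density in the integers. We also prove the Erd\H{o}s discrepancy theorem on sparse multiplicative sets, such as the sums of two squares. The main new tool is a form of the Maynard--Tao theorem for products of three primes from an arbitrary set of positive upper density, which requires no hypothesis on the distribution of that set in arithmetic progressions.
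\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We call $f\colon\N\to\C$ {\em multiplicative} if $f(1)=1$ and $f(mn)=f(m)f(n)$ for coprime $m,n$, and {\em completely multiplicative} if coprimality is not needed. This article is about the multiplicative functions that satisfy
$$
\sup_{x\geq 1}\Big|\sum_{n\leq x}f(n)\Big|<+\infty .
$$
Non-principal Dirichlet characters are the model examples. Chudakov~\cite{Ch56} conjectured that there are no others among the completely multiplicative functions that take finitely many values and vanish at finitely many primes. Ruzsa~\cite[Problem~22]{Ru99} later asked for a description of all completely multiplicative examples.

Progress came with Tao's solution of the Erd\H{o}s discrepancy problem~\cite{TaoEDP}, which rules out completely multiplicative functions of modulus one. Klurman~\cite{Kl17} then classified the multiplicative examples with values $\pm1$, and Klurman and Mangerel~\cite{KM18} proved Chudakov's conjecture. The strongest result on Ruzsa's problem is due to Klurman, Mangerel, Pohoata, and Ter\"av\"ainen~\cite{KMPT21}, who solved it for functions that are not small on average over the integers.

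Two kinds of functions remained out of reach: those supported on a set of density zero, and the complex valued ones that are not completely multiplicative. Our main result, Theorem~\ref{T:main}, gives one criterion that covers both under a mild condition on $|f(p)|$. We outline the results here and state them precisely in Section~\ref{S:Results}.

\smallskip

{\em Sparse multiplicative functions.} Consider a completely multiplicative function with
$$
|f(p)|=1\ \text{ for } p\equiv 1 \!\!\pmod 4,\qquad f(p)=0\ \text{ for all other primes}.
$$
Can the values $f(p)$ be chosen so that the partial sums are bounded? Tao's two-point correlation theorem~\cite{TaoChowla}, on which the above results rest, says nothing here, since the correlations of $f$ vanish trivially. The authors of \cite{KMPT21} remark that going beyond their hypothesis would appear to require a version of that theorem for sparse functions, uniform in the shifts. We show that no such estimate is needed. The answer is negative, and it stays negative if the primes $1$ modulo $4$ are replaced by any set of positive upper density that omits infinitely many primes (Corollary~\ref{C:complete}).

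\smallskip

{\em Complex valued multiplicative functions.} Without complete multiplicativity there are many more examples. For instance, if $\sum_p|\alpha_p|<+\infty$, then the multiplicative function given by
$$
f(2^k):=-1,\qquad f(p^k):=e(\alpha_p),\quad p\geq 3,\ k\in\N,
$$
has modulus one and bounded partial sums, and is in general not periodic. Aymone~\cite{Ay22} studied periodic examples and pointed out that no criterion is known in the complex valued case. We show that the right condition is absolute summability.

\smallskip

{\em Discrepancy on sparse sets.} Our argument for sparse functions uses little about their signs. It shows that every assignment of signs to the sums of two squares has unbounded discrepancy on homogeneous arithmetic progressions, even on those with prime difference (Theorem~\ref{T:EDP}).

\subsection{Notation}
The letter $p$ denotes a prime. We let $e(t):=e^{2\pi it}$ and $[N]:=\{1,\dots,N\}$, and $\S^1$ is the unit circle. We write $\E_{n\in[N]}$ and $\lE_{n\in[N]}$ for the averages with weights proportional to $1$ and $1/n$. For a set of primes $T$, we let $\langle T\rangle$ be the set of positive integers all of whose prime factors lie in $T$. The constant function $1$ counts as the primitive Dirichlet character of conductor $1$. On $\N$ the symbol $*$ denotes Dirichlet convolution, and on $\R$ it denotes ordinary convolution.

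\section{Main results}\label{S:Results}

\subsection{Structural results for functions with bounded partial sums}
\subsubsection{A known result}
\begin{theorem}[\cite{KMPT21}]\label{T:KMPT}
Let $f\colon\N\to\C$ be completely multiplicative with
\begin{equation}\label{E:dense}
\sum_p\frac{1-|f(p)|}{p}<+\infty.
\end{equation}
Then $f$ has bounded partial sums if and only if there exist a non-principal Dirichlet character $\chi$ and $t\in\R$ such that $f(p)=\chi(p)p^{it}$ outside a finite set of primes, on which $|f(p)|<1$.
\end{theorem}

\subsubsection{New results}
We replace \eqref{E:dense} by the following much weaker condition.
\begin{definition}\label{D:nondeg}
A set of primes $\CP$ has {\em positive upper density} if
$$
\limsup_{x\to\infty}\sum_{p\in\CP,\ x<p\leq x^2}\frac1p>0 .
$$
A multiplicative function $f\colon\N\to\C$ is {\em non-degenerate} if
\begin{enumerate}
\item\label{I:nd1} $\limsup_{p\to\infty}|f(p)|\geq1$, and
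\item\label{I:nd2} for some $\kappa>0$ the set $\{p\colon |f(p)|\geq\kappa\}$ has positive upper density.
\end{enumerate}
\end{definition}
Every set of primes with positive upper Dirichlet density qualifies. Both conditions hold if $|f(p)|\geq1$ on a set of positive upper density.

\begin{theorem}\label{T:main}
Let $f\colon\N\to\C$ be a non-degenerate multiplicative function. Then the following are equivalent:
\begin{enumerate}
\item\label{I:m1} For some $c\in\C$ and $\tau\in\R$ we have
\begin{equation}\label{E:hyp}
\sum_{n\leq x}f(n)=c\,x^{1+i\tau}+O(1),\qquad x\geq 1.
\end{equation}
\item\label{I:m2} For some primitive Dirichlet character $\chi$ and $t\in\R$ we have
\begin{equation}\label{E:l1}
\sum_p\sum_{k\geq1}\big|f(p^k)-\chi(p)\,p^{it}f(p^{k-1})\big|<+\infty .
\end{equation}
\end{enumerate}
When these hold, $f$ has bounded partial sums if and only if either $\chi\neq1$, or $\sum_{k\geq0}f(p^k)\,p^{-k(1+it)}=0$ for some prime $p$.
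\end{theorem}
\begin{remarks}
$\bullet$ Condition \eqref{E:l1} says that $f(n)=n^{it}(\chi*h)(n)$ for a multiplicative function $h$ with $\sum_n|h(n)|<+\infty$.

$\bullet$ If $c\neq0$, our proof that \eqref{E:hyp} implies \eqref{E:l1} does not use non-degeneracy. For completely multiplicative $f$ and $\tau=0$, this case answers another question of Ruzsa and was obtained in \cite{KMPT21}.

$\bullet$ If $c=0$, some assumption is needed, since any summable function has bounded partial sums. We make no claim about degenerate functions; see Section~\ref{SS:Problems}.
\end{remarks}
Theorem~\ref{T:main} is proved in Section~\ref{SS:proofmain}. The argument has three stages. In Section~\ref{S:Thin} we use a sieve to exclude sparse functions. In Section~\ref{S:Finite} we show that \eqref{E:hyp} is inherited, with a uniform constant, by the functions that retain only finitely many Euler factors of $f$. In Section~\ref{S:Summable} we show that this uniformity forces \eqref{E:l1}.

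\begin{corollary}\label{C:complete}
Let $f\colon\N\to\C$ be completely multiplicative.
\begin{enumerate}
\item\label{I:c1} (Ruzsa's problem) The conclusion of Theorem~\ref{T:KMPT} holds whenever $f$ is non-degenerate.
\item\label{I:c2} (Chudakov's problem) Suppose that $|f|$ takes values in $\{0,1\}$ and that $\{p\colon f(p)\neq0\}$ has positive upper density. Then $f$ has bounded partial sums if and only if $f(n)=\chi(n)n^{it}$, $n\in\N$, for some non-principal Dirichlet character $\chi$ and $t\in\R$.
\end{enumerate}
\end{corollary}
Part \eqref{I:c2} was known when $\sum_{f(p)=0}1/p<+\infty$, see \cite{KMPT21}. The next result extends Klurman's classification \cite{Kl17} of the functions with values $\pm1$.

\begin{corollary}\label{C:finite}
A non-degenerate multiplicative function with finitely many values satisfies $\sum_{n\leq x}f(n)=cx+O(1)$ for some $c\in\C$ if and only if it is periodic.
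\end{corollary}
Both corollaries are proved in Section~\ref{SS:corollaries}.

\subsection{The Erd\H{o}s discrepancy problem on sparse sets}
\begin{definition}
A multiplicative function $f$ is {\em thin} if for all $\varepsilon,P>0$ there exists $z\in\N$, with all prime factors larger than $P$, such that $|f(z)|\leq\varepsilon$.
\end{definition}
For example, $f$ is thin if it vanishes at infinitely many primes.

\begin{theorem}\label{T:EDP}
Let $f$ be a bounded multiplicative function that is non-degenerate and thin. Then every $a\colon\N\to\C$ with $|a|=|f|$ satisfies
$$
\sup_{p}\,\sup_{N\in\N}\Big|\sum_{n=1}^Na(pn)\Big|=+\infty .
$$
\end{theorem}
\begin{remarks}
$\bullet$ The sequence $a$ need not be multiplicative, and $f$ may be the indicator of the sums of two squares.

$\bullet$ Let $\CP$ have positive upper density. Then $\langle\CP\rangle$ can be given signs with bounded sums on all homogeneous progressions if and only if $\CP$ omits a finite and non-empty set of primes. In that case a real Dirichlet character works. The other cases are excluded by Theorem~\ref{T:EDP} and by \cite{TaoEDP}.
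\end{remarks}
Theorem~\ref{T:EDP} is proved in Section~\ref{SS:EDP}.

\subsection{Clusters of products of three primes}
We call the forms $L_i(n)=a_in+b_i$, $i\in[k]$, with $a_i\in\N$ and $b_i\in\Z$, {\em admissible} if $a_ib_j\neq a_jb_i$ for $i\neq j$, and no prime divides $L_1(n)\cdots L_k(n)$ for all $n\in\Z$.

\begin{theorem}\label{T:clusters}
Let $\CP$ be a set of primes with positive upper density. There exists a finite set of primes $E$ such that for every $m\in\N$ there is $k\in\N$ with the following property. If $L_1,\dots,L_k$ are admissible and no prime of $E$ divides $a_1\cdots a_k$, then for infinitely many $n\in\N$ at least $m$ of the numbers $L_i(n)$ are products of three distinct primes of $\CP$.
\end{theorem}
\begin{remarks}
$\bullet$ The set $E$ is needed. Take for $\CP$ the primes $1$ modulo $4$, and forms that are always $3$ modulo $4$.

$\bullet$ Bounded gaps between products of primes from a given set were studied by Thorne~\cite{Th08} and by Liu, Park, and Song~\cite{LPS17} under equidistribution assumptions. We cannot make such assumptions, since we know nothing about the primes on which $f$ is supported.
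\end{remarks}
Theorem~\ref{T:clusters} is proved in Section~\ref{S:Clusters}. The key point is that a sieve weight is non-negative, so its multiplicative Fourier coefficients are bounded by its mean. This lets the large sieve take the place of the Bombieri--Vinogradov theorem.

\subsection{Open problems}\label{SS:Problems}
Our method says nothing when, for example, $|f(p)|=1/2$ for all $p$. We expect no new examples of this kind.
\begin{conjecture}
Theorem~\ref{T:main} holds for all multiplicative functions that satisfy condition \eqref{I:nd2} of Definition~\ref{D:nondeg}.
\end{conjecture}
We are less sure about the density assumption.
\begin{question*}
Does part \eqref{I:c2} of Corollary~\ref{C:complete} hold if we only assume that $\sum_{f(p)\neq0}1/p=+\infty$?
\end{question*}

\section{Background}\label{S:Background}
We state here the four results from the literature on which the proofs depend.

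\subsection{Sieve estimates}
The first is the large sieve inequality of Bombieri and Davenport, see \cite[Th\'eor\`eme~8]{Bo74}.
\begin{theorem}\label{T:LS}
Let $Q\geq1$, and let $(c_n)$ be supported on those integers of an interval with $N$ elements that have no prime factor $\leq Q$. Then
$$
\sum_{q\leq Q}\log(Q/q)\sum_{\substack{\chi\bmod q\\ \text{primitive}}}\Big|\sum_nc_n\chi(n)\Big|^2\leq(N+Q^2)\sum_n|c_n|^2 .
$$
\end{theorem}

The second describes the Maynard--Tao weights. For large $R$ let
$$
w:=\log\log\log R,\qquad W:=\prod_{p\leq w}p,\qquad B:=\frac{\phi(W)}{W}\log R .
$$
Given $F\colon[0,\infty)^k\to\R$ and $\bd=(d_1,\dots,d_k)\in\N^k$, let
$$
\lambda_\bd:=\mu(d_1)\cdots\mu(d_k)\,F\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_k}{\log R}\Big).
$$
\begin{theorem}[\cite{Ma15,Po14}]\label{T:MT}
For every $A>0$ there exist $k\geq2$, a bounded function $F$ supported on $\{t_1+\dots+t_k\leq1\}$, and numbers $I>0$ and $J_1,\dots,J_k\geq AI/k$, such that the following holds. Let $V\leq R^{O(1)}$ be coprime to $W$, with $V/\phi(V)\to1$ as $R\to\infty$. Then
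\begin{align}
\sum_{\bd,\bd'}\frac{\lambda_\bd\lambda_{\bd'}}{\prod_j[d_j,d_j']}&=\frac{I+o(1)}{B^k},\label{E:MT1}\\
\sum_{\bd,\bd'\colon d_i=d_i'=1}\frac{\lambda_\bd\lambda_{\bd'}}{\prod_j\phi([d_j,d_j'])}&=\frac{J_i+o(1)}{B^{k-1}},\qquad i\in[k],\label{E:MT2}
\end{align}
where both sums are restricted to $\bd,\bd'$ for which the least common multiples $[d_j,d_j']$ are pairwise coprime and coprime to $WV$.
\end{theorem}
\begin{remark}
Let $F$ be a finite linear combination of tensor products of smooth compactly supported functions, and $G:=\partial_1\cdots\partial_kF$. Then \cite[Lemma~4.1]{Po14} gives both asymptotics, with $I=\int G^2$ and $J_i=\int(\int G\,dt_i)^2$. The bound on $J_i$ is achieved by approximating in $L^2$ the symmetric function used to prove \cite[Proposition~4.3]{Ma15}, for which $kJ_i/I\to\infty$ as $k\to\infty$.
\end{remark}

\subsection{Pretentious multiplicative functions}
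A completely multiplicative function $g\colon\N\to\S^1$ is {\em pretentious} if $\sum_p|g(p)-\chi(p)p^{it}|^2/p<+\infty$ for some primitive character $\chi$ and $t\in\R$. The next statement combines Tao's theorem \cite[Theorem~1.3]{TaoChowla} with a lemma of Elliott \cite[Lemma~17]{El10}, which supplies arbitrarily large scales at which Tao's hypothesis holds.
\begin{theorem}\label{T:Tao}
If $g$ is not pretentious, then there exist $N_l\to\infty$ such that
$$
\lim_{l\to\infty}\lE_{n\in[N_l]}\,g(an+b)\,\overline{g(an+b')}=0
$$
for all $a\in\N$ and distinct integers $b,b'\geq0$.
\end{theorem}

Lastly, we use a concentration estimate of Tur\'an--Kubilius type, in the form given by Frantzikinakis, Lema\'nczyk, and de la Rue \cite[Lemma~5.3]{FLR23}.
\begin{theorem}\label{T:conc}
Let $\theta_p\in[-1/2,1/2)$ satisfy $\sum_p\theta_p^2/p<+\infty$, and let $v(n):=\prod_{p\mid n}e(\theta_p)$. Then, with an absolute implied constant,
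$$
\limsup_{N\to\infty}\E_{n\in[N]}\Big|v(n)-e\Big(\sum_{p\leq N}\frac{\theta_p}{p}\Big)\Big|^2\ll\sum_p\frac{\theta_p^2}{p}.
$$
\end{theorem}

\section{Clusters of products of three primes - Proof of Theorem~\ref{T:clusters}}\label{S:Clusters}
We first show that only boundedly many characters correlate with $\CP$. We then remove from the sieve one prime from each of their conductors. This device is familiar from the treatment of an exceptional modulus, see for example \cite{BFM16}.

\subsection{The exceptional characters}
Fix $\delta>0$ and a sequence of values $x\to\infty$ along which $\CP_x:=\CP\cap(x,x^2]$ satisfies $\sum_{p\in\CP_x}1/p\geq\delta$. All asymptotic notation in this section refers to this sequence. Let $\CL:=\log x$, and let $\mathcal F$ be the set of primitive characters of conductor at most $x^{1/4}$. For $\chi\in\mathcal F$ let
$$
\theta_\chi(u):=\sum_{p\in\CP_x}\frac{\chi(p)}p\,\one_{[0,1]}(\log p-u),\qquad
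\sigma_\chi^2:=\CL\int_\R|\theta_\chi(u)|^2\,du .
$$
Each $\theta_\chi$ is supported on $[\CL-1,2\CL]$. For $u$ in this interval, Theorem~\ref{T:LS} with $Q:=x^{1/2}$ and Chebyshev's bound give
$$
\sum_{\chi\in\mathcal F}|\theta_\chi(u)|^2\ll\frac{e^u}{\CL}\sum_{e^u\leq p\leq e^{u+1}}\frac1{p^2}\ll\frac1{\CL^2}.
$$
Hence $\sum_{\chi\in\mathcal F}\sigma_\chi^2\leq C_0$ for an absolute constant $C_0$.

Let $\eta:=\delta^3/(16C_0)$, and call $\chi\in\mathcal F\setminus\{1\}$ {\em exceptional} if $\sigma_\chi>\eta$. There are at most $D:=C_0/\eta^2$ exceptional characters. We pick one prime factor of the conductor of each, and let $E_x$ be the set of these primes. After passing to a subsequence, we can assume that $E_x$ is the union of a fixed set $E$ and of primes that tend to infinity with $x$. This is the set $E$ of the theorem.

Let $\Theta_\chi:=\theta_\chi*\theta_\chi*\theta_\chi$ and $K:=\one_{[0,1]}*\one_{[0,1]}*\one_{[0,1]}$. Then $0\leq K\leq\one_{[0,3]}$ and
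\begin{equation}\label{E:Theta}
\Theta_\chi(v)=\sum_{p_1,p_2,p_3\in\CP_x}\frac{\chi(\ell)}{\ell}\,K(\log\ell-v),\qquad \ell:=p_1p_2p_3 .
\end{equation}
By the Cauchy--Schwarz inequality,
$$
|\Theta_\chi(v)|\leq\|\theta_\chi\|_1\|\theta_\chi\|_2^2\leq(\CL+1)^{1/2}\|\theta_\chi\|_2^3\leq2\sigma_\chi^3/\CL.
$$
Therefore, for every $v\in\R$,
\begin{equation}\label{E:minor}
\sum_{\chi\neq1\text{ not exceptional}}|\Theta_\chi(v)|\leq\frac{2\eta C_0}{\CL}=\frac{\delta^3}{8\CL}.
\end{equation}

\subsection{The scale and the weights}
Given $m$, we apply Theorem~\ref{T:MT} with $A:=10^5\,2^Dm\,\delta^{-3}$. This determines $k$ and $F$. Let $L_1,\dots,L_k$ be as in Theorem~\ref{T:clusters}. From now on $x$ is large in terms of these forms.

The function $\Theta_1$ is non-negative, is supported on $[3\CL-3,6\CL]$, and has integral at least $\delta^3$. So $v\mapsto\sum_i\Theta_1(v+\log a_i)$ has integral at least $k\delta^3$ and is supported on an interval of length $4\CL$. Hence there exists $X\gg x^3$ with
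\begin{equation}\label{E:major}
\sum_{i=1}^k\Theta_1(\log(a_iX))\geq\frac{k\delta^3}{4\CL}.
\end{equation}

Let $R:=x^{1/10}$ and
$$
U:=\prod_{p\leq w,\ p\notin E_x}p,\qquad V:=\prod_{p>w,\ p\in E_x}p .
$$
Since $|E_x|\leq D$, the number $V$ satisfies the assumptions of Theorem~\ref{T:MT}. Every prime factor of $a_1\cdots a_k$ divides $U$, and every prime factor of $a_ib_j-a_jb_i$, $i\neq j$, is at most $w$. By admissibility there exists $n_0$ with $L_1(n_0)\cdots L_k(n_0)$ coprime to $U$. We let
$$
\nu(n):=\one_{n\equiv n_0\ (U)}\Big(\sum_{\bd\colon d_j\mid L_j(n),\ (d_j,WV)=1\ \forall j}\lambda_\bd\Big)^2 .
$$
At most $R^{1+o(1)}$ of the $\lambda_\bd$ are non-zero, so $\nu\leq R^{2+o(1)}$.

No prime $p>w$ divides two of the numbers $L_j(n)$. So, when we expand the square, only terms with pairwise coprime $[d_j,d_j']$ appear, and each restricts $n$ to one class modulo $U\prod_j[d_j,d_j']$. The total rounding error is $R^{2+o(1)}$, which is negligible, and \eqref{E:MT1} gives
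\begin{equation}\label{E:S1}
\sum_{X/2\leq n\leq21X}\nu(n)\leq(21I+o(1))\,\frac{X}{UB^k}.
\end{equation}

\subsection{The Fourier expansion of the weights}
Fix $i\in[k]$. Let $M$ be the product of $a_iU$ and all primes in $(w,R]$ that do not divide $V$. For $\ell\in(\Z/M\Z)^\times$ let
$$
\nu_i(\ell):=\one_{\ell\equiv L_i(n_0)\ (a_iU)}\Big(\sum_{\bd}\lambda_\bd\Big)^2,
$$
where the sum is over those $\bd$ with $d_i=1$ such that, for $j\neq i$, the number $d_j$ is coprime to $WV$ and divides $a_j\ell+a_ib_j-a_jb_i$. If $\ell=L_i(n)$, this last number equals $a_iL_j(n)$. Consequently, for an integer $\ell$ with no prime factor $\leq x$,
\begin{equation}\label{E:nui}
\nu_i(\ell)=\nu(n)\ \text{ if }\ell=L_i(n),\qquad \nu_i(\ell)=0\ \text{ if }\ell\notin L_i(\Z).
\end{equation}

Expanding the square expresses $\nu_i$ as a linear combination of indicators of reduced residue classes, with moduli $a_iU\prod_{j\neq i}[d_j,d_j']$, where the $[d_j,d_j']$ are again pairwise coprime. These moduli are at most $x^{1/4}$ and are not divisible by any prime of $E_x$. Hence
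$$
\nu_i=\sum_\chi c_i(\chi)\,\chi,
$$
where the sum is over non-exceptional $\chi\in\mathcal F$ with conductor dividing $M$. The coefficient $c_i(\chi)$ is the mean of $\nu_i\overline\chi$ on $(\Z/M\Z)^\times$. Since $\nu_i\geq0$, we get
\begin{equation}\label{E:positivity}
|c_i(\chi)|\leq c_i(1).
\end{equation}
Moreover, since $\phi(a_iU)=a_i\phi(U)$, equation \eqref{E:MT2} gives
\begin{equation}\label{E:mean}
c_i(1)=\frac{J_i+o(1)}{a_i\,\phi(U)\,B^{k-1}} .
\end{equation}

\subsection{End of the proof}
With $\ell:=p_1p_2p_3$, let
$$
Z_i:=\sum_{p_1,p_2,p_3\in\CP_x}\frac{\nu_i(\ell)}{\ell}\,K(\log\ell-\log(a_iX))\geq0 .
$$
By \eqref{E:Theta}, \eqref{E:minor}, and \eqref{E:positivity},
$$
Z_i=\sum_\chi c_i(\chi)\,\Theta_\chi(\log(a_iX))\geq c_i(1)\Big(\Theta_1(\log(a_iX))-\frac{\delta^3}{8\CL}\Big).
$$
So \eqref{E:major} gives $\sum_iZ_i/c_i(1)\geq k\delta^3/(8\CL)$. Using \eqref{E:mean} and $J_i\geq AI/k$, we deduce
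\begin{equation}\label{E:S2}
\sum_{i=1}^ka_iZ_i\geq\frac{\delta^3(AI+o(1))}{8\CL\,\phi(U)B^{k-1}} .
\end{equation}

The right hand side is $x^{o(1)}$ in size. The triples with a repeated prime contribute $O(R^{2+o(1)}/x)$ to the left hand side, so they can be discarded. Every other $\ell$ comes from six triples, and contributes only if $a_iX\leq\ell\leq e^3a_iX$. Let $r(n)$ be the number of $i$ such that $L_i(n)$ is a product of three distinct primes of $\CP_x$. Then \eqref{E:nui} and \eqref{E:S2} give
$$
\sum_{X/2\leq n\leq21X}r(n)\,\nu(n)\geq\frac{\delta^3(AI+o(1))\,X}{48\CL\,\phi(U)B^{k-1}} .
$$
Comparing with \eqref{E:S1}, we find $n\geq X/2$ with
$$
r(n)\geq(1-o(1))\,\frac{\delta^3A}{1008}\cdot\frac{UB}{\phi(U)\CL}.
$$
Since
$$
\frac{UB}{\phi(U)\CL}=\frac1{10}\prod_{p\in E_x,\ p\leq w}\Big(1-\frac1p\Big)\geq\frac{2^{-D}}{10},
$$
our choice of $A$ gives $r(n)\geq m$. As $X\to\infty$, there are infinitely many such $n$. \qed

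\section{Results for thin multiplicative functions}\label{S:Thin}
In this section we prove Theorem~\ref{T:EDP} and exclude thin functions from Theorem~\ref{T:main}. The plan is to find an interval in which $f$ is negligible outside a large cluster, and in which every subset of the cluster is cut out by a homogeneous progression. The signs on the cluster then no longer matter.

Clearing the gaps of an admissible tuple by congruences is an idea used by Banks, Freiberg, and Turnage-Butterbaugh~\cite{BFT15}. The Chinese remainder theorem is also used, in a different way, in the rotation trick of \cite{KMPT21}.

\subsection{Isolated clusters}
\begin{lemma}\label{L:isolated}
Let $f$ be bounded, multiplicative, non-degenerate, and thin, and let $A>0$. There exist a finite interval $\mathcal I\subset\N$, a set $\mathcal C\subset\mathcal I$, and a prime $q_S$ for each $S\subset\mathcal C$, such that:
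\begin{enumerate}
\item\label{I:i1} $\sum_{n\in\mathcal C}|f(n)|\geq A$.
\item\label{I:i2} The prime $q_S$ divides every $n\in S$ exactly once, and divides no $n\in\mathcal C\setminus S$.
\item\label{I:i3} If $n\in\mathcal I\setminus\mathcal C$, then $|f(n)|\leq1/|\mathcal I|$. If in addition $q_S\mid n$, then $|f(n/q_S)|\leq1/|\mathcal I|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa$ be as in Definition~\ref{D:nondeg}. We apply Theorem~\ref{T:clusters} to $\CP:=\{p\colon|f(p)|\geq\kappa\}$ with $m\geq2A/\kappa^3$, and get $E$ and $k\geq2$. Since $\limsup_p|f(p)|\geq1$, we can choose distinct primes $q_S>k$ outside $E$, one for each $S\subset[k]$, such that $\prod_S\min(1,|f(q_S)|)\geq1/2$.

Next we choose distinct positive multiples $s_1,\dots,s_k$ of $k!$ with
$$
s_i\equiv q_S\pmod{q_S^2}\ \text{ if }i\in S,\qquad s_i\equiv1\pmod{q_S^2}\ \text{ if }i\notin S.
$$
Let $H:=\max_is_i$. Since $f$ is thin, there are pairwise coprime integers $z_j$, one for each $j\in[H]\setminus\{s_1,\dots,s_k\}$, such that $|f(z_j)|\leq1/(H\|f\|_\infty)$. We can take all their prime factors to exceed $H$, the $q_S$, and the elements of $E$. Let $M:=\prod_Sq_S^2\prod_jz_j^2$, and choose $r\in\N$ with
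$$
r\equiv0\pmod{q_S^2},\qquad r+j\equiv z_j\pmod{z_j^2}
$$
for all $S$ and $j$. Finally, let
$$
d_i:=\prod_{S\ni i}q_S,\qquad L_i(n):=\frac{Mn+r+s_i}{d_i},\qquad i\in[k].
$$

These forms have integer coefficients, and their leading coefficients have no prime factor in $E$. They are pairwise non-proportional because the $s_i$ are distinct. We check that they have no fixed prime divisor.
\begin{itemize}
\item No $L_i(n)$ is divisible by $q_S$, since $Mn+r+s_i\equiv s_i\pmod{q_S^2}$.
\item No $L_i(n)$ is divisible by a prime $p\mid z_j$, since $Mn+r+s_i\equiv s_i-j\pmod p$ and $0<|s_i-j|<p$.
\item If $p\nmid M$, then each form has one root modulo $p$, and for $p\leq k$ these roots coincide.
\end{itemize}

So Theorem~\ref{T:clusters} gives $n\in\N$ such that $|f(L_i(n))|\geq\kappa^3$ for at least $m$ values of $i$. Let $\mathcal I:=Mn+r+[H]$ and $\mathcal C:=\{Mn+r+s_i\colon i\in[k]\}$, and identify subsets of $\mathcal C$ with subsets of $[k]$.

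Property \eqref{I:i1} holds because $L_i(n)$ is coprime to $d_i$ and $|f(d_i)|\geq1/2$. Property \eqref{I:i2} holds by the choice of the $s_i$. Every element of $\mathcal I\setminus\mathcal C$ has the form $z_jn'$ with $n'$ coprime to $z_j$, and so does its quotient by $q_S$ when this is an integer. This gives \eqref{I:i3}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:EDP}}\label{SS:EDP}
We apply Lemma~\ref{L:isolated}. Sorting the numbers $a(n)$, $n\in\mathcal C$, by the sign of their real or imaginary parts, we find $S\subset\mathcal C$ with
\begin{equation}\label{E:S}
\Big|\sum_{n\in S}a(n)\Big|\geq A/4 .
\end{equation}
By \eqref{I:i2} and \eqref{I:i3}, the sum of $a$ over the multiples of $q_S$ in $\mathcal I$ has modulus at least $A/4-1$. This sum is a difference of two sums of the form $\sum_{n\leq N}a(q_Sn)$, and $A$ is arbitrary. \qed

\subsection{The modulus of \texorpdfstring{$f$}{f}}
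{\em From here until the end of Section~\ref{SS:all}, we assume that $f$ is multiplicative and satisfies \eqref{E:hyp}, and that either $c\neq0$ or $f$ is non-degenerate.}

Taking differences in \eqref{E:hyp}, we see that $f$ is bounded. We also see that there is a constant $C$ such that, with $c':=c(1+i\tau)$,
\begin{equation}\label{E:window}
\limsup_{n\to\infty}\Big|\sum_{j=1}^Hf(n+j)-c'Hn^{i\tau}\Big|\leq C\qquad\text{for every }H\in\N .
\end{equation}

\begin{proposition}\label{P:notthin}
The function $f$ is not thin, and $\sum_p\big||f(p)|-1\big|<+\infty$.
\end{proposition}
\begin{proof}
Suppose that $f$ is thin. Using congruences $n+j\equiv z_j\pmod{z_j^2}$ as above, we find for every $H$ arbitrarily large $n$ with $|f(n+j)|\leq1/H$ for all $j\in[H]$. Then \eqref{E:window} gives $|c'|H\leq C+1$ for every $H$, so $c=0$. Thus $f$ is non-degenerate, and its partial sums are bounded by some $C_1$.

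We apply Lemma~\ref{L:isolated} and choose $S$ as in \eqref{E:S} with $a:=f$. By \eqref{I:i2} and \eqref{I:i3},
$$
\Big|f(q_S)\sum_{n\colon q_Sn\in\mathcal I}f(n)-\sum_{n\in S}f(n)\Big|\leq\|f\|_\infty .
$$
Hence $A/4\leq(2C_1+1)\|f\|_\infty$, which is false for large $A$.

So there exist $\varepsilon,P>0$ such that $\varepsilon\leq\prod_{p\in T}|f(p)|\leq\|f\|_\infty$ for every finite set $T$ of primes larger than $P$. This implies $\sum_{p>P}\big|\log|f(p)|\big|<+\infty$.
\end{proof}

\section{Reduction to finitely many primes}\label{S:Finite}
The goal of this section is Proposition~\ref{P:uniform}. Following \cite[Section~5]{FLR23}, we approximate a pretentious function by its small primes, up to a unimodular factor that depends on the scale and need not converge.

\subsection{Periodic approximation}
Let $u$ be a bounded multiplicative function and $T$ a finite set of primes. We let $u_T$ be the multiplicative function that agrees with $u$ on powers of primes in $T$ and equals $1$ on all other prime powers. We write $u_{\leq y}$ when $T$ consists of the primes up to $y$.

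Truncating the exponents of the primes in $T$ shows that $u_T$ is a limit in mean of uniformly bounded periodic functions with periods in $\langle T\rangle$. It also shows that on any residue class whose modulus has no prime factor in $T$, the function $u_T$ has mean value $\prod_{p\in T}\gamma_p$, where
\begin{equation}\label{E:gamma}
\gamma_p:=\Big(1-\frac1p\Big)\sum_{k\geq0}\frac{u(p^k)}{p^k}=1+\frac{u(p)-1}p+O\Big(\frac1{p^2}\Big).
\end{equation}

\begin{lemma}\label{L:approx}
Suppose that $\sum_p\big||u(p)|-1\big|$ and $\sum_p|u(p)-1|^2/p$ converge. Then there exist $\zeta_{y,N}\in\S^1$ such that
$$
\lim_{y\to\infty}\limsup_{N\to\infty}\E_{n\in[N]}\,|u(n)-\zeta_{y,N}\,u_{\leq y}(n)|=0 .
$$
If $u(p)\geq0$ for all $p$, we can take $\zeta_{y,N}=1$.
\end{lemma}
\begin{proof}
Write $u(p)=|u(p)|e(\theta_p)$ with $\theta_p\in[-1/2,1/2)$, taking $\theta_p=0$ if $u(p)\geq0$. Then $\sum_p\theta_p^2/p<+\infty$. The integers divisible by the square of a prime $p>y$ have upper density $O(1/y)$. For all other $n$ we have
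$$
u(n)=u_{\leq y}(n)\prod_{p\mid n,\ p>y}|u(p)|\prod_{p\mid n,\ p>y}e(\theta_p).
$$
The first product tends to $1$ uniformly in $n$ as $y\to\infty$. To the second we apply Theorem~\ref{T:conc}, with $\theta_p$ replaced by $0$ for $p\leq y$.
\end{proof}

\subsection{Pretentiousness}
The next step is a variant of an argument from \cite{TaoEDP}.
\begin{proposition}\label{P:pret}
There exist a primitive character $\chi$ and $t\in\R$ such that $\sum_p|f(p)-\chi(p)p^{it}|^2/p<+\infty$.
\end{proposition}
\begin{proof}
Let $g\colon\N\to\S^1$ be completely multiplicative with $f(p)=g(p)|f(p)|$ for all $p$. By Proposition~\ref{P:notthin}, it suffices to show that $g$ is pretentious. Suppose that it is not, and let $(N_l)$ be given by Theorem~\ref{T:Tao}.

By Lemma~\ref{L:approx}, the function $f\overline g$ is a limit in mean, hence also in logarithmic mean, of uniformly bounded periodic functions. Splitting into residue classes, we deduce that
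$$
\lim_{l\to\infty}\lE_{n\in[N_l]}\,f(n+j)\,\overline{f(n+j')}=0\qquad\text{for distinct }j,j'\in\N .
$$
We can assume that $\rho:=\lim_l\lE_{n\in[N_l]}|f(n)|^2$ exists. Since $f$ is not thin, $|f|$ is bounded away from zero on the integers coprime to some fixed modulus, so $\rho>0$. Then
$$
\lim_{l\to\infty}\lE_{n\in[N_l]}\Big|\sum_{j=1}^Hf(n+j)\Big|^2=\rho H,
$$
and \eqref{E:window} gives $\big|\sqrt{\rho H}-|c'|H\big|\leq C$ for every $H$. This is impossible.
\end{proof}

\subsection{A uniform bound}
Let $\chi$ and $t$ be as in Proposition~\ref{P:pret}, and let $q$ be the conductor of $\chi$. We write $f_0(n):=f(n)n^{-it}=(\chi*h)(n)$, where $h$ is multiplicative and
$$
h(p^k)=f_0(p^k)-\chi(p)f_0(p^{k-1}),\qquad k\geq1 .
$$
These values are bounded, and the series in \eqref{E:l1} equals $\sum_p\eta_p$, where
$$
\eta_p:=\sum_{k\geq1}|h(p^k)| .
$$

Let $T$ be a finite set of primes containing those that divide $q$. The function $F_T:=\chi*(h\one_{\langle T\rangle})$ agrees with $f_0$ on powers of primes in $T$, and with $\chi$ on all other prime powers. Its mean value is $\beta_T:=\one_{q=1}\sum_{d\in\langle T\rangle}h(d)/d$. Let $\psi(y):=\sum_{n\leq y}\chi(n)-\one_{q=1}\,y$ for $y\geq0$. This function is bounded, right-continuous, and $q$-periodic. We let
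\begin{equation}\label{E:Delta}
\Delta_T(y):=\sum_{n\leq y}F_T(n)-\beta_Ty=\sum_{d\in\langle T\rangle}h(d)\,\psi(y/d),\qquad y\geq0 .
\end{equation}

\begin{proposition}\label{P:uniform}
There is a finite set of primes $T_0$, containing those that divide $q$, such that $\|\Delta_T\|_\infty\leq4C+\|f\|_\infty$ for every finite $T\supset T_0$.
\end{proposition}
\begin{proof}
Let $\tilde\chi$ be the completely multiplicative function with $\tilde\chi(p)=\chi(p)$ for $p\nmid q$ and $\tilde\chi(p)=1$ for $p\mid q$. Let $u:=f_0\overline{\tilde\chi}$, so that $F_T=\tilde\chi\,u_T$. By Propositions~\ref{P:notthin} and \ref{P:pret}, Lemma~\ref{L:approx} applies to $u$.

Since $2\Re(u(p)-1)=|u(p)|^2-1-|u(p)-1|^2$, equation \eqref{E:gamma} shows that $\sum_p\big||\gamma_p|-1\big|<+\infty$. We choose $T_0$ so that $\prod_{p\notin T_0}\min(1,|\gamma_p|)\geq1/2$.

Fix $T\supset T_0$ and $H,b\in\N$. If $Q$ is a large enough power of $\prod_{p\in T}p$, then $F_T(n+j)=F_T(j)$ for all multiples $n$ of $Q$ and all $j\in[b+H]$. For $y\geq\max T$, the function $\tilde\chi\,u_{\leq y}$ equals $F_Tu_{T'}$, where $T'$ is the set of primes up to $y$ that are not in $T$. So Lemma~\ref{L:approx} gives, for $j\in[b+H]$,
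\begin{equation}\label{E:localmean}
\lim_{y\to\infty}\limsup_{N\to\infty}\Big|\E_{n\in[N],\,Q\mid n}\,f_0(n+j)-\zeta_{y,N}\,F_T(j)\prod_{p\in T'}\gamma_p\Big|=0 .
\end{equation}
On the other hand, \eqref{E:window} implies that
$$
\limsup_{n\to\infty}\Big|\sum_{j=1}^H\big(f_0(n+j)-f_0(n+b+j)\big)\Big|\leq2C .
$$
We average this over the multiples of $Q$. Using \eqref{E:localmean} and $\prod_{p\in T'}|\gamma_p|\geq1/2$, we get
$$
\Big|\sum_{j=1}^HF_T(j)-\sum_{j=1}^HF_T(b+j)\Big|\leq4C .
$$
Averaging over $b\in\N$ gives $|\Delta_T(H)|\leq4C$ for every $H\in\N$. Since $|\beta_T|\leq\|f\|_\infty$, the result follows.
\end{proof}

\section{Summability and proof of the structural results}\label{S:Summable}
We now show that $\sum_p\eta_p<+\infty$. We treat each prime separately using a Riesz product. We then show that large primes contribute almost additively to the oscillation of $\Delta_T$.

\subsection{A single prime}
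\begin{lemma}\label{L:oneprime}
For every prime $p$ we have $\eta_p<+\infty$.
\end{lemma}
\begin{proof}
Let $T:=T_0\cup\{p\}$ and $\Delta:=\Delta_T$. For $p'\in T$ and $k\geq0$ let
$$
G_{p'}(k):=\sum_{j\geq0}h(p'^{\,k+j})\,\overline\chi(p'^{\,j})\,p'^{\,-j}.
$$
Then
\begin{equation}\label{E:hG}
h(p'^{\,k})=G_{p'}(k)-\overline\chi(p')\,G_{p'}(k+1)/p' ,
\end{equation}
so it suffices to show that $\sum_k|G_p(k)|<+\infty$.

\smallskip

{\em The Fourier coefficients of $\Delta$.} Since $\Delta$ is bounded, integration by parts gives, for $\theta\neq0$,
\begin{align*}
\widehat\Delta(\theta):=\lim_{Y\to\infty}\frac1Y\int_0^Y\Delta(y)e(-\theta y)\,dy
&=\frac1{2\pi i\theta}\lim_{N\to\infty}\E_{n\in[N]}F_T(n)e(-n\theta)\\
&=\frac1{2\pi i\theta}\sum_{d\in\langle T\rangle}\frac{h(d)}d\,\widehat\chi(d\theta),
\end{align*}
where $\widehat\chi(\alpha):=\lim_N\E_{n\in[N]}\chi(n)e(-n\alpha)$. We have $\widehat\chi(\alpha)=0$ unless $q\alpha\in\Z$. Since $\chi$ is primitive, $\widehat\chi(a/q)=\overline\chi(a)\,\mathfrak g/q$ for all $a\in\Z$, where $\mathfrak g\neq0$ is a Gauss sum.

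Let $r=\prod_{p'\in T}p'^{\,k_{p'}}$, and let $a\neq0$ be coprime to $r$. For $\theta=a/(qr)$ only the multiples $d$ of $r$ contribute, and we get
\begin{equation}\label{E:coeff}
\widehat\Delta\Big(\frac a{qr}\Big)=\frac{\mathfrak g\,\overline\chi(a)}{2\pi ia}\prod_{p'\in T}G_{p'}(k_{p'}) .
\end{equation}
By \eqref{E:hG}, the numbers $G_{p'}(0)$ and $G_{p'}(1)$ cannot both vanish. Let $r_0$ be the product of those $p'\in T\setminus\{p\}$ with $G_{p'}(0)=0$, and let $\theta_k:=1/(qr_0p^k)$. It follows from \eqref{E:coeff} that there is a constant $\gamma\neq0$ such that, for $k\geq1$ and $p\nmid a$,
\begin{equation}\label{E:coeff2}
\widehat\Delta(a\theta_k)=\gamma\,\one_{(a,r_0)=1}\,\frac{\overline\chi(a)}a\,G_p(k).
\end{equation}

\smallskip

{\em The Riesz product.} Let $\mathcal K\subset\N$ be a finite set contained in one class modulo $4$. Choose signs $\epsilon_k$ such that
$$
\Big|\sum_{k\in\mathcal K}\epsilon_kG_p(k)\Big|\geq\frac12\sum_{k\in\mathcal K}|G_p(k)| .
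$$
Let $\omega:=1$ if $\chi(-1)=-1$ and $\omega:=i$ otherwise, and let
$$
\Pi(y):=\prod_{k\in\mathcal K}\big(1+\epsilon_k\Re(\omega\,e(-\theta_ky))\big)\geq0 .
$$
The terms of $\Pi-1$ are indexed by non-zero vectors $\xi\in\{-1,0,1\}^{\mathcal K}$. Suppose that the support of $\xi$ has largest element $k$ and smallest element $k-4j$. The corresponding term is a multiple of $e(-a\theta_ky)$, where $a=\sum_l\xi_lp^{k-l}$. Here $p\nmid a$ and $|a|\geq16^j/2$. In particular $\Pi$ has mean value $1$, so the mean value of $\Delta\cdot(\Pi-1)$ has modulus at most $2\|\Delta\|_\infty$.

We compute this mean value using \eqref{E:coeff2}. The terms with $j=0$ contribute $\gamma\omega\sum_k\epsilon_kG_p(k)$. For fixed $k$ and $j\geq1$, the coefficients have total modulus at most $2^{j-1}$. So all terms with $j\geq1$ contribute at most
$$
|\gamma|\sum_{k\in\mathcal K}|G_p(k)|\sum_{j\geq1}2^{j-1}\cdot\frac2{16^j}=\frac{|\gamma|}7\sum_{k\in\mathcal K}|G_p(k)| .
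$$
Hence $(\frac12-\frac17)|\gamma|\sum_{k\in\mathcal K}|G_p(k)|\leq2\|\Delta\|_\infty$. As $\mathcal K$ is arbitrary, the lemma follows.
\end{proof}

\subsection{All primes}\label{SS:all}
For bounded $\Phi\colon[0,\infty)\to\C$ let
$$
\osc(\Phi):=(\sup\Re\Phi-\inf\Re\Phi)+(\sup\Im\Phi-\inf\Im\Phi).
$$
This quantity is subadditive and invariant under dilations of the variable. It satisfies $\osc(\Phi)\leq4\|\Phi\|_\infty$ and $\osc(z\Phi)\leq2|z|\osc(\Phi)$ for $z\in\C$.

\begin{lemma}\label{L:growth}
Let $\Phi$ be a uniform limit of bounded right-continuous functions with integer periods, and let $\varepsilon>0$. There exists $P$ with the following property. If the complex numbers $z_{p,k}$, for $p>P$ and $k\in\N$, satisfy $\eta:=\sum|z_{p,k}|<+\infty$, then $\Psi(y):=\Phi(y)+\sum z_{p,k}\Phi(y/p^k)$ satisfies
$$
\osc(\Psi)\geq(1+\eta/3)\osc(\Phi)-\varepsilon(1+\eta).
$$
\end{lemma}
\begin{proof}
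A uniform change of size $\varepsilon'$ in $\Phi$ changes both sides by $O(\varepsilon'(1+\eta))$. So we can assume that $\Phi$ is right-continuous with period $Q\in\N$. By truncation, we can also assume that only finitely many $z_{p,k}$ are non-zero.

Choose $y_+,y_-$ such that $\delta:=\Phi(y_+)-\Phi(y_-)$ satisfies $|\delta|\geq\osc(\Phi)/3$. Then choose $P$ such that $|\Phi(y)-\Phi(y_\pm)|\leq\varepsilon/4$ for $y\in[y_\pm,y_\pm+Q/P]$.

Let $y_0\geq0$ and signs $s(p,k)\in\{+,-\}$ be given, and consider $y=y_0+Qm$ with $m\in\N$. The class of $y/p^k$ modulo $Q$ depends only on the last $k$ digits of $m$ in base $p$. As the $k$-th of these digits varies, the class runs through $p$ equally spaced points of $\R/Q\Z$. So we can choose the digits one at a time in order to place $y/p^k$ in $[y_{s(p,k)},y_{s(p,k)}+Q/P]$ modulo $Q$, for each relevant $k$. By the Chinese remainder theorem we can do this for all relevant $p$ at once. For this $y$,
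$$
\Big|\Psi(y)-\Phi(y_0)-\sum z_{p,k}\,\Phi(y_{s(p,k)})\Big|\leq\varepsilon\eta/4 .
$$
Optimizing over $y_0$ and the signs, we get
$$
\sup\Re\Psi-\inf\Re\Psi\geq\sup\Re\Phi-\inf\Re\Phi+\sum|\Re(z_{p,k}\delta)|-\varepsilon\eta/2,
$$
and similarly for the imaginary parts. Adding the two bounds gives $\osc(\Psi)\geq\osc(\Phi)+\eta|\delta|-\varepsilon\eta$.
\end{proof}

\begin{proposition}\label{P:summable}
We have $\sum_p\eta_p<+\infty$.
\end{proposition}
\begin{proof}
Suppose not, and let $T\supset T_0$ be finite. By Lemma~\ref{L:oneprime}, the series in \eqref{E:Delta} converges uniformly, so Lemma~\ref{L:growth} applies to $\Phi:=\Delta_T$. We have $\osc(\Delta_T)>0$, since $\Delta_T$ has a jump at $1$. We take $\varepsilon:=\osc(\Delta_T)/1000$ and $P>\max T$.

Since $\sum_{p>P}\eta_p=+\infty$, there is a finite set $T'$ of primes larger than $P$ such that $\eta:=\sum_{p\in T'}\eta_p\geq1/40$, and either $T'$ is a single prime or $\eta\leq1/20$. We have
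$$
\Delta_{T\cup T'}(y)=\sum_{d\in\langle T'\rangle}h(d)\,\Delta_T(y/d).
$$
The terms where $d$ is $1$ or a prime power form a function $\Psi$ as in Lemma~\ref{L:growth}. If $T'$ is a single prime, there are no other terms. Otherwise, the remaining terms satisfy $\sum|h(d)|\leq e^\eta-1-\eta\leq\eta/20$. In both cases, using $1+\eta\leq41\eta$,
$$
\osc(\Delta_{T\cup T'})\geq\Big(1+\frac\eta3-\frac{1+\eta}{1000}-\frac\eta{10}\Big)\osc(\Delta_T)\geq\Big(1+\frac1{240}\Big)\osc(\Delta_T).
$$
Iterating this estimate contradicts Proposition~\ref{P:uniform}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{SS:proofmain}
The implication $\eqref{I:m1}\implies\eqref{I:m2}$ is Proposition~\ref{P:summable}.

Conversely, suppose that \eqref{E:l1} holds, so that $f(n)=n^{it}(\chi*h)(n)$ with $\sum_d|h(d)|<+\infty$. With $q$ and $\psi$ as before, partial summation gives, for $y\geq1$,
$$
\sum_{m\leq y}\chi(m)m^{it}=\one_{q=1}\frac{y^{1+it}}{1+it}-it\int_1^y\psi(u)\,u^{it-1}\,du+O(1).
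$$
The function $\psi$ is the sum of a constant and a function with bounded primitive, so the second term is $O(1)$. The resulting estimate also holds, trivially, for $0<y<1$. We apply it with $y:=x/d$, multiply by $h(d)d^{it}$, and sum over $d$. This gives
$$
\sum_{n\leq x}f(n)=\one_{q=1}\,\frac{x^{1+it}}{1+it}\sum_{d\geq1}\frac{h(d)}d+O(1),
$$
which proves \eqref{I:m1}.

Finally, if $q=1$, then $\sum_dh(d)/d$ equals the absolutely convergent product
$$
\prod_p\Big(1-\frac1p\Big)\sum_{k\geq0}\frac{f(p^k)}{p^{k(1+it)}},
$$
which vanishes exactly when one of its factors does. This proves the last assertion. \qed

\subsection{Proof of Corollaries~\ref{C:complete} and \ref{C:finite}}\label{SS:corollaries}
Let $f$ be completely multiplicative. A prime $p$ with $f(p)\neq\chi(p)p^{it}$ contributes
$$
|f(p)-\chi(p)p^{it}|\sum_{k\geq0}|f(p)|^k
$$
to \eqref{E:l1}. This is finite exactly when $|f(p)|<1$, and it is at least $1$ when $\chi(p)\neq0$. So \eqref{E:l1} holds if and only if there are finitely many such primes and $|f(p)|<1$ for each of them.

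In that case $\sum_kf(p^k)p^{-k(1+it)}=(1-f(p)p^{-1-it})^{-1}\neq0$ for all $p$, so the partial sums are bounded if and only if $\chi\neq1$. Replacing a character by the primitive one that induces it only adds finitely many primes with $|f(p)|<1$ to the exceptional set. This proves part \eqref{I:c1} of Corollary~\ref{C:complete}. In part \eqref{I:c2}, the function $f$ is non-degenerate and vanishes at the exceptional primes, so $f(n)n^{-it}$ is itself a non-principal Dirichlet character.

For Corollary~\ref{C:finite}, periodic functions clearly satisfy the stated estimate. Conversely, if the estimate holds, then \eqref{E:l1} gives $f(p)-\chi(p)p^{it}\to0$. For $t\neq0$, the prime number theorem shows that $p^{it}$ accumulates at every point of $\S^1$. This is impossible because $f$ and $\chi$ take finitely many values, so $t=0$. The terms of \eqref{E:l1} now take finitely many values, hence almost all of them vanish. Thus $h$ has finite support, and $f=\chi*h$ is periodic. \qed

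\end{document}
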